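\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exemple}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pic}{\mathrm{pic}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pro}{Pro}
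\DeclareMathOperator{\Symp}{Symp}

\title{Symplectic homeomorphisms preserve rational Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homeomorphism which is locally a uniform limit of symplectic embeddings preserves all rational Chern classes. This is the symplectic counterpart of Novikov's theorem on Pontryagin classes. The result holds in continuous families, and we extend the rational Chern classes to topological symplectic manifolds. The proof uses the microlocal analysis of sheaves of spectra.
\end{abstract}

\maketitle

\section{Introduction}

This article uses the microlocal theory of sheaves to study the tangent bundle in $C^0$ symplectic geometry. A symplectic homeomorphism is a homeomorphism which is locally a uniform limit of smooth symplectic embeddings (Definition \ref{sympeo}). Such a map has no differential, so it has no apparent reason to respect the complex structure that a symplectic form puts on the tangent bundle. We show that it does so rationally.

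\begin{thm}\label{main}
Let $h\colon M\to M'$ be a symplectic homeomorphism between smooth symplectic manifolds. Then, for every $k$,
\[h^*c_k(TM')=c_k(TM)\quad\text{in } H^{2k}(M;\Q).\]
The same holds for the vertical tangent bundles when $h$ is a symplectic homeomorphism between two smooth families of symplectic manifolds.
\end{thm}

Novikov's theorem on the topological invariance of rational Pontryagin classes \cite{No} takes care of the even components of the Chern character. The odd components are not even invariant under diffeomorphisms, and they are our subject. One cannot argue by smoothing $h$: local approximations are not known to patch together, and a continuous family of $C^0$ limits is not known to be a limit of smooth families.

It follows that the Chern numbers of a closed symplectic manifold are $C^0$ invariants (Corollary \ref{numbers}), and that the rational homotopy of $U(n)$ survives in the $C^0$ closure of $\Symp(\R^{2n})$ (Corollary \ref{group}). We also extend the rational Chern classes to topological symplectic manifolds (Theorem \ref{extension}).

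The closest earlier results concern the Maslov class, a relative version of $c_1$. Its $C^0$ rigidity is due to Membrez and Opshtein \cite{MO}. Asano, Ike, Kuo and Li \cite{AIKL} proved the $C^0$ rigidity of Maslov data for Legendrians in cosphere bundles. Beyond the Maslov class, such data carry only torsion information. In the smooth setting, higher rational information was obtained by Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} for the Gauss map of a nearby Lagrangian. Cristofaro-Gardiner and Zhang \cite{CZ} showed that a topological symplectic manifold has a canonical bi-Lipschitz structure, and so found homeomorphic symplectic $4$-manifolds which are not symplectically homeomorphic. Their invariant cannot separate two forms on one smooth manifold. On the flexible side, Buhovsky and Opshtein \cite{BO} showed that a symplectic homeomorphism can squeeze a symplectic submanifold of codimension four.

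Our starting point is the homological differential calculus of Vichery \cite{Vic}. It replaces $df$ by the microsupport of the constant sheaf on the epigraph of $f$, and it handles uniform limits by making them monotone. The main idea here is that the same sheaf, with coefficients in the sphere spectrum, also remembers the second differential, through the sphere of its negative space. We show that this makes the inertia index of three Lagrangians, refined to a spherical fibration, a $C^0$ invariant (Theorem \ref{inertia}). One spherical fibration carries only torsion information. We therefore use infinitely many, given by the cyclic permutations of $M^q$ for $q=3^r$. Each of them determines the odd part of the Chern character modulo $q$.

Several ingredients are borrowed. Limits of quantized Hamiltonian flows were studied by Asano--Ike \cite{AI} and Guillermou--Viterbo \cite{GV}. Writing $\varphi\times\varphi^{-1}$ locally as a commutator is a device used by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. The bundles attached to cyclic permutations are the obstruction bundles of orbifold cohomology \cite{FG}. The passage from cyclic groups of prime power order to rational information is inspired by the cyclotomic trace \cite{BHM}.

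\section{Review on symplectic homeomorphisms and sheaves}

\subsection{Geometrical part and notations}

We fix a smooth manifold $B$ of parameters, possibly a point. Maps between spaces over $B$ commute with the projections, and products of such spaces are taken over $B$.

\begin{definition}\label{sympeo}
A homeomorphism $\varphi(b,z)=(b,\varphi_b(z))$ between open subsets of $B\times\R^{2n}$ is \emph{symplectic} if every point has a neighborhood $B'\times O$ such that each $\varphi_b|_O$, $b\in B'$, is a uniform limit of smooth symplectic embeddings of $O$.
\end{definition}

The approximations need not depend continuously on $b$. If embeddings $\varphi_j$ of $O$ converge uniformly to an embedding $\varphi$, then on each compact subset of $\varphi(O)$ the inverses $\varphi_j^{-1}$ are eventually defined and converge uniformly to $\varphi^{-1}$ (see \cite[\S2]{CZ}). Hence symplectic homeomorphisms are stable under inverses, as well as under compositions and products.

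\begin{definition}
A \emph{topological symplectic family} is a second countable Hausdorff space over $B$ with a maximal atlas whose transition maps are symplectic homeomorphisms. A homeomorphism between two such families is \emph{symplectic} if it is so in charts. When $B$ is a point, we speak of a topological symplectic manifold.
\end{definition}

A \emph{smooth family} is a submersion $M\to B$ with a smooth fibrewise symplectic form. By Darboux's theorem with parameters, it is a topological symplectic family. We write $TM$ for its vertical tangent bundle, with a compatible complex structure.

Sheaves take values in spectra, and $\bS$ is the sphere spectrum. Categories are $\infty$-categories, and $\Hom$ denotes the spectrum of morphisms. A sheaf on a topological manifold $Y$ is \emph{invertible} if it is locally a shift of the constant sheaf $\bS_Y$. This is the same thing as a stable spherical fibration. Isomorphism classes of invertible sheaves form the group $\pic^0(Y)$ of a cohomology theory. A virtual vector bundle $\nu$ defines an invertible sheaf $\bS^\nu$ by fibrewise one-point compactification. For complex bundles this is the $J$-homomorphism, which is induced by a map of spectra $ku\to\pic$.

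\subsection{Microsupport}

The theory of the microsupport $SS$ of \cite{KS} is valid for sheaves of spectra, see \cite{RS,Zh}. For a manifold $E$, let $\cT(T^*E)$ be Tamarkin's category \cite{Tam}. It is the left orthogonal, among sheaves on $E\times\R$, of those with $SS\subset\{\tau\le0\}$. For an object $F$ we set
\[\partial F=\overline{\{(x,-\xi/\tau)\ ;\ (x,t;\xi,\tau)\in SS(F),\ \tau>0\}}\subset T^*E.\]
For a continuous function $f$, put $F_f=\bS_{\{t\ge f(x)\}}$. Then $\partial F_f$ is the homological subdifferential of \cite{Vic}. It is the graph of $df$ when $f$ is smooth.

Convolution in $t$ is denoted by $*$, and $F_f*F_g=F_{f+g}$. For smooth $f$, the equivalence $F_f*-$ translates $\partial F$ by $df$. The category $\cT$ of a point is symmetric monoidal and acts on $\cT(T^*E)$. Translation by $c$ in $t$ is $T_c=\bS_{[c,\infty[}*-$, and for $c\ge0$ there is a natural morphism $\tau_c\colon F\to T_cF$. In any presentable $\cT$-module we have
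\begin{equation}\label{cont}
F\simeq\varinjlim_{c\downarrow0}T_{-c}F .
\end{equation}
In particular, $F=0$ if $\tau_c$ vanishes on $F$ for every $c>0$.

We use the following results. For spectral coefficients see \cite{KSZ}, and also \cite{Zh} for the bound in (S1) and for the K\"unneth formula. The antipodal image of $U$ is denoted by $U^a$.

\begin{enumerate}[(S1)]
\item For $U\subset T^*E$ open, the objects with $\partial F\cap U=\emptyset$ form a $\cT$-submodule stable under colimits. Let $\cT(U)$ be the quotient. The quotient functor has a fully faithful $\cT$-linear left adjoint. The resulting projector $P_U\to\id$ satisfies $\partial(P_UF)\subset\overline U$.
\item External convolution $\boxtimes$ identifies $\cT(U)\otimes_\cT\cT(V)$ with $\cT(U\times V)$, and $P_U\otimes P_V$ with $P_{U\times V}$. The $\cT$-module $\cT(U)$ is dualizable with dual $\cT(U^a)$. Thus colimit preserving $\cT$-linear functors $\cT(U)\to\cT(V)$ correspond to kernels in $\cT(U^a\times V)$. If $\cK$ is the kernel of a functor $\Theta$ between the whole categories, then $P_{U^a\times V}\cK$ is the kernel of $P_V\Theta P_U$.
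\item The Fourier--Legendre transform is a $\cT$-linear autoequivalence of $\cT(T^*\R^N)$. It rotates $\partial F$ by a quarter turn and exchanges $F_0$ with $\bS_{\{0\}\times[0,\infty[}$, up to shifts.
\end{enumerate}

We denote by $L$ the zero section of $T^*\R^N$. An object with $\partial F\subset T^*_0\R^N$ vanishes over $\R^N\setminus\{0\}$. By (S3), the objects with $\partial F\subset L$ are therefore the $V*F_0$ with $V\in\cT$.

\subsection{Parameters and Hamiltonian flows}

Put $\cT_B=\cT(T^*B)$. An object $F$ of $\cT(T^*(B\times\R^N))$ has restrictions $F_b$ to the fibres. From now on we write
\[\partial F=\overline{\textstyle\bigcup_b\{b\}\times\partial F_b}\subset B\times T^*\R^N .\]
By (S2), the fibre of $P_{T^*B'\times U}F$ over $b\in B'$ is $P_UF_b$. So $F$ vanishes in $\cT(T^*B'\times U)$ exactly when $\partial F$ misses $B'\times U$.

For $W\subset B\times T^*\R^N$ open, let $\cT(W)$ be the quotient by the objects with $\partial F\cap W=\emptyset$. It is a $\cT_B$-module, and each of its objects has a well defined closed set $\partial F\subset W$. We call a functor \emph{linear} if it is $\cT_B$-linear and preserves colimits. Since $\cT(B'\times U)=\cT_{B'}\otimes_\cT\cT(U)$, statements (S1)--(S3) extend to such products by base change, with $\boxtimes$ and kernels taken over $B$.

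Finally we need the quantization of Hamiltonian isotopies of \cite{GKS}, with parameters as in Remark 3.9 there. For spectral coefficients see \cite{Ku,KSZ}.

\begin{enumerate}[(S1)]\setcounter{enumi}{3}
\item Let $B$ be a ball, and let $H$ be a smooth function on $B\times T^*\R^N$ such that the $H_b$ are supported in a fixed compact set. There is a linear autoequivalence $K_H$, compatible with restriction to the fibres, with $K_0=\id$ and the following properties.
\begin{enumerate}[a)]
\item $\partial(K_HF)_b$ is the image of $\partial F_b$ by the time-one map of $H_b$.
\item $K_HF_0\simeq F_0$ if $H$ vanishes near $B\times L$.
\item If $|H-H'|\le c$, there are morphisms of linear functors $K_H\to T_cK_{H'}\to T_{2c}K_H$ whose composite is $\tau_{2c}$.
\end{enumerate}
\end{enumerate}
Property c) is the stability theorem of Asano and Ike (see \cite{AI}). Its two morphisms are the continuation maps for $H\le H'+c\le H+2c$.

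\section{Calculus of germs}

\subsection{Definitions}

Fix $b_0\in B$ and $N\ge1$, and put $o=(b_0,0)\in B\times T^*\R^N$. In this section we shrink $B$ around $b_0$ whenever it is convenient.

\begin{definition}
The \emph{category of germs} is $\cG=\varinjlim_{W\ni o}\cT(W)$, the quotient by the objects with $o\notin\partial F$. The \emph{category of scalars} is $\cG_0=\varinjlim_{B'\ni b_0}\cT_{B'}$. It acts on $\cG$.
\end{definition}

\begin{lemma}\label{torsion}
For every $F$ and every $c>0$, the morphism $\tau_c\colon F\to T_cF$ is zero in $\cG$.
\end{lemma}

\begin{proof}
Choose $H$ independent of $b$, with $|H|\le c/2$, whose time-one map displaces the closure of a small ball $U$ centered at $0$. By (S4), $\tau_c$ on $P_UF$ factors through $T_{c/2}K_HP_UF$. This object is zero in $\cG$ by (S1) and (S4), while $P_UF\simeq F$ in $\cG$.
\end{proof}

Let $A\in\Pro(\cG_0)$ be the tower $(\bS_{[0,a[})_{a\to0}$. The cone of $A*F\to F$ is the tower $(T_aF)_{a\to 0}$, whose transition maps vanish in $\cG$. Hence
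\begin{equation}\label{unit}
A*F\simeq F\quad\text{in }\Pro(\cG).
\end{equation}

\begin{definition}
Let $f$ be a smooth function on $B\times\R^N$ and let $p$ be the projection along $\R^N$. We define $\gamma_f(F)\in\Pro(\cG_0)$ to be the tower $p_!(F_{-f}*P_UF)[N]$, where $U$ runs over the balls centered at $0$ in $T^*\R^N$.
\end{definition}

By adjunction, $\gamma_f(F)$ corepresents the functor $V\mapsto\Hom_\cG(F,V*F_f)$ on $\cG_0$. It is therefore determined by this functor.

\begin{definition}
A smooth function $f$ on $B\times\R^N$ is \emph{clean of index $d$} at a point if $f=|u|^2-|v|^2$, with $v\in\R^d$, in some smooth fibre coordinates $x=(w,u,v)$ centered at this point.
\end{definition}

\subsection{An equivalent description of morphisms}

Put $\mu(G)=(\Gamma_{\{t\ge0\}}G)_{(b_0,0,0)}$. For $G=F_f$, this is the spectral version of the local group which detects the singular points of $f$ in \cite{Vic}.

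\begin{prop}\label{micro}
There is a natural isomorphism $\Hom_\cG(F_0,G)\simeq\mu(G)$. In particular $\End_\cG(F_0)\simeq\bS$, generated by the identity.
\end{prop}

\begin{proof}
The exact functor $\mu$ vanishes when $o\notin\partial G$, so it is defined on $\cG$. The generator $1$ of $\mu(F_0)=\bS$ gives a natural map $\Hom_\cG(F_0,G)\to\mu(G)$. Since $G$ can be shifted, it suffices to show that this map is bijective on $\pi_0$.

Put $g_a(x)=\max(0,a-|x|^2)$ and consider, for $a>0$, the fibre sequence
\[\ell_a\to F_0\to F_{g_a},\qquad \ell_a=\bS_{\{0\le t<a-|x|^2\}} .\]
Then $\mu(G)$ is the colimit of $\Hom(\ell_a,G)$ as $a\to0$ and $B$ shrinks. Near $x=0$ the morphism $F_0\to F_{g_a}$ factors through $\tau_{a/2}$, so it is zero in $\cG$.

We first prove injectivity. After replacing $G$ by an isomorphic germ, a given morphism $F_0\to G$ in $\cG$ comes from a morphism of sheaves. If its class in $\mu(G)$ is zero, it vanishes on some $\ell_a$. It then factors through $F_0\to F_{g_a}$, so it is zero in $\cG$.

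For surjectivity, note that $\ell_a\to F_0$ has a section $s$ in $\cG$. Since $\mu(F_{g_a})=0$, the map $\mu(\ell_a)\to\mu(F_0)$ is an isomorphism. So $\mu(s)(1)$ is the class of $\id_{\ell_a}$. The class of any $v\colon\ell_a\to G$ is thus the image of $v\circ s$.
\end{proof}

\begin{lemma}\label{morse}
If $f$ is clean of index $d$ at $(b_0,0)$, then $\gamma_f(F_0)\simeq A[d]$.
\end{lemma}

\begin{proof}
By Proposition \ref{micro}, $\gamma_f(F_0)$ corepresents $V\mapsto\mu(V*F_f)$. This functor depends only on the germ of $f$, and not on the fibre coordinates. So we may assume that $f=|u|^2-|v|^2$ everywhere. The functor is then corepresented by the tower $p_!(F_{-f}*\ell_a)[N]$, and $F_{-f}*\ell_a$ is the fibre of $F_{g_0-f}\to F_{g_a-f}$.

For $a\ge0$, the stalk at $t$ of $p_!F_{g_a-f}$ is $\Gamma_c(Z;\bS)$, where
\[Z=\{\,|v|^2\le t+|u|^2,\quad |w|^2+2|u|^2\ge a-t\,\}.\]
The projection of $Z$ onto $Z\cap\{v=0\}$ is proper and its fibres are balls. So we may restrict to $v=0$. For $t\ge a$, the set $Z\cap\{v=0\}$ is all of $\R^{N-d}$. For $t<a$, it is a closed set which avoids the origin and is stable under dilations of ratio at least $1$. Its radial projection then has fibres which are closed rays or empty, so $\Gamma_c$ vanishes.

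Restriction from the constant sheaf on $\{v=0\}\times\R$ therefore identifies $p_!F_{g_a-f}$ with $\bS_{[a,\infty[}[d-N]$, compatibly in $a$. Taking fibres gives the result.
\end{proof}

\subsection{Recognition of germs}

\begin{prop}\label{recog}
Let $Z\subset\R^N$ be a linear subspace with conormal $\Lambda$, and put $F'=\bS_{B\times Z\times[0,\infty[}$. Assume that $\partial F\subset B\times\Lambda$ near $o$. If $\gamma_f(F)\simeq A[d]$ and $\gamma_f(F')\simeq A[d']$ for some $f$, then $F\simeq F'[d-d']$ in $\cG$.
\end{prop}

\begin{proof}
We first show that $F\boxtimes F'\simeq F'\boxtimes F$ near the origin. Let $G$ be the inverse image of $F\boxtimes F'$ by the submersion
\[(\theta,x,y)\mapsto(x\cos\theta+y\sin\theta,\,-x\sin\theta+y\cos\theta).\]
Let $\theta^*$ be the variable dual to $\theta$. At a point of $\partial G_b$ coming from $(z,w)\in\partial F_b\times\partial F'_b$, we have $\theta^*=\pm\omega(z,w)$. Since $\Lambda$ is Lagrangian, $\theta^*$ vanishes on the part of $\partial G$ lying over $B\times U_1$, for a small round ball $U_1\subset T^*\R^{2N}$.

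View $G$ as the kernel of a functor $\Theta\colon\cT(T^*\R)\to\cT(B\times U_1)$. By (S2), $\Theta P_{\{\theta^*\ne0\}}=0$. For a bounded half-open interval $I$ we have $\Gamma_c(I;\bS)=0$. So $\bS_{I\times[0,\infty[}$ is left orthogonal to all the $V*F_0$, and hence lies in the image of $P_{\{\theta^*\ne0\}}$. Thus $\Theta$ inverts the restrictions from $[0,\pi/2]$ to each of its endpoints. This gives $G|_{\theta=0}\simeq G|_{\theta=\pi/2}$, which means that
\[F\boxtimes F'\simeq F'\boxtimes F\quad\text{in }\cT(B\times U_0\times U_0)\]
for a small ball $U_0$.

Apply the tower of linear functors $p_!(F_{-f}*P_U-)[N]$, $U\subset U_0$, to the first factor. We obtain $\gamma_f(F)*F'\simeq\gamma_f(F')*F$ in $\Pro(\cG)$. By \eqref{unit}, $F'[d]\simeq F[d']$ in $\Pro(\cG)$. We conclude because $\cG\to\Pro(\cG)$ is fully faithful.
\end{proof}

\begin{prop}\label{unique}
Let $W$ be a neighborhood of $o$, and let $\Psi$ be a linear endofunctor of $\cT(W)$ with $\partial(\Psi F)\subset\partial F$ for all $F$. If $\Psi F_0\simeq F_0$ in $\cG$, then the functor induced by $\Psi$ on a smaller neighborhood is isomorphic to the identity. Moreover, evaluation at $F_0$ is an isomorphism
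\[\varinjlim_{W\ni o}\End(\id_{\cT(W)})\simeq\End_\cG(F_0).\]
\end{prop}

\begin{proof}
We may take $W=B\times U_0$. Let $\cK$ be the kernel of $\Psi$. If $U,V\subset U_0$ satisfy $\overline U\cap V=\emptyset$, then $P_V\Psi P_U=0$ by (S1). By (S2), $\partial\cK$ is therefore contained in the conormal of the diagonal $\Delta\subset\R^{2N}$.

The direct image with compact supports along $\R^{2N}$ of the kernel of a functor $\Theta$ is $p_!\Theta(F_0)$. Hence $\gamma_0(\cK)$ is the tower $p_!P_U\Psi P_UF_0[2N]$. The natural map $P_U\Psi P_U\to P_U\Psi$ is an isomorphism, because $\Psi$ does not increase $\partial$. Thus
\[\gamma_0(\cK)\simeq\gamma_0(\Psi F_0)[N]\simeq A[N]\]
by Lemma \ref{morse}. The same computation applies to the kernel $\cK_\Delta=\bS_{B\times\Delta\times[0,\infty[}$ of the identity. Proposition \ref{recog} gives $\cK\simeq\cK_\Delta$ as germs, which is the first assertion.

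The colimit in the second assertion is the spectrum of endomorphisms of the germ of $\cK_\Delta$. A linear change of variables and a partial Fourier transform carry $\cK_\Delta$ to a shift of $F_0$. By Proposition \ref{micro}, both sides are $\bS$, generated by the identity.
\end{proof}

\subsection{Limiting behavior}

We now quantize germs of symplectic homeomorphisms.

\begin{thm}\label{quant}
Let $\varphi$ be a symplectic homeomorphism between neighborhoods of $o$, which fixes $o$ and maps the germ of $B\times L$ onto itself. For every small enough neighborhood $W$ of $o$, there is a linear equivalence $\Phi\colon\cT(W)\to\cT(\varphi(W))$ such that $\partial(\Phi F)=\varphi(\partial F)$ for all $F$, and $\Phi F_0\simeq F_0$.
\end{thm}

\begin{proof}
(i) \emph{A continuous Hamiltonian.} Take $B$ to be a ball. Choose a ball $O\ni0$ such that $\varphi$ is defined near $\overline B\times\overline O$ and each $\varphi_b|_O$ is a uniform limit of symplectic embeddings. On $T^*\R^N\times T^*\R^N$ consider
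\[H(z,w)=\eta(|z|^2+|w|^2)\,\omega(z,w).\]
We choose $\eta$, constant near $0$, so that $H$ has compact support in $O\times O$ and its time-one map $s$ is $(z,w)\mapsto(w,-z)$ near the origin. Since $H$ vanishes on $L\times L$, the map $s$ preserves $L\times L$. Put
\[H_b=H\circ(\varphi_b^{-1}\times\id),\qquad s_b=(\varphi_b\times\id)\circ s\circ(\varphi_b^{-1}\times\id),\]
extended by zero and by the identity. These are continuous in all variables and supported in a fixed compact set. The function $H_b$ vanishes on $L\times L$, and the homeomorphism $s_b$ preserves $L\times L$. After shrinking $B$, there is a smaller ball $O'\ni0$ such that
\begin{equation}\label{swap}
s_b(z,w)=(\varphi_b(w),-\varphi_b^{-1}(z))\quad\text{on }O'\times O'.
\end{equation}
For fixed $b$, replace $\varphi_b$ by its approximations in these formulas. This gives smooth compactly supported Hamiltonians $H_{b,j}$ converging uniformly to $H_b$, whose time-one maps converge uniformly to $s_b$.

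(ii) \emph{A monotone limit.} Choose smooth functions $G_k$ as in (S4), vanishing near $B\times L\times L$, with $|G_k(b,\cdot)-H_b|\le2^{-k-2}$. Then $|G_k-G_{k+1}|\le2^{-k-1}$, so the morphisms of (S4) define a linear functor
\[K=\varinjlim_k\,T_{-2^{-k}}K_{G_k}.\]
For $c\ge0$ we have $\pi_0\Hom(F_0,T_cF_0)=\Z\tau_c$. Under the isomorphisms $K_{G_k}F_0\simeq F_0$, each transition map is thus an integer multiple of some $\tau_c$. By (S4)c) the integer is $\pm1$. So \eqref{cont} gives $KF_0\simeq F_0$.

We claim that
\begin{equation}\label{bound}
\partial(KF)_b\subset s_b(\partial F_b).
\end{equation}
Let $V$ be a ball whose closure misses the right hand side. For large $j$, the object $K_{H_{b,j}}F_b$ is zero in $\cT(V)$. By (S4)c), $\tau_{2^{-k}}$ vanishes on $(K_{G_k}F)_b$ in $\cT(V)$. For any $k_0$, the colimit is the cone of an endomorphism of the direct sum of the terms with $k\ge k_0$. Hence $\tau_{2^{1-k_0}}$ vanishes on $(KF)_b$ in $\cT(V)$. As $k_0$ is arbitrary, $(KF)_b$ is zero in $\cT(V)$.

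(iii) \emph{Splitting off one factor.} After shrinking $B$, there are balls $U\subset O'$ and $D\subset\R^N$ centered at $0$ such that
\begin{equation}\label{sheet}
z\in L,\quad w\in\overline U\cup L,\quad s_b(z,w)\in U\times T^*D\quad\Longrightarrow\quad(z,w)\in O'\times O'.
\end{equation}
Suppose not, and take a sequence of counterexamples with $b\to b_0$ and $U,D$ shrinking to $0$. It is bounded, because the $s_b$ move points by a bounded amount. A limit point is a nonzero $(z,w)\in L\times L$ such that $s_{b_0}(z,w)$ lies over the origin of $\R^{2N}$. But $s_{b_0}(z,w)\in L\times L$, so $s_{b_0}(z,w)=0=s_{b_0}(0)$. This contradicts injectivity.

Let $y$ be the base coordinate of the second factor, and put
\[\Theta(F)=K(F_0\boxtimes F)|_{y=0},\qquad W=\{(b,w)\,;\ w\in U,\ \varphi_b(w)\in U\}.\]
Assume that $\partial F\subset B\times(\overline U\cup L)$, and let $V=U\setminus\varphi_b(\partial F_b\cap\overline{O'})$. By \eqref{swap}, \eqref{bound} and \eqref{sheet}, $K(F_0\boxtimes F)_b$ is zero in $\cT(V\times T^*D)$. By (S2), its restriction to $y=0$ is zero in $\cT(V)$. Therefore
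\begin{equation}\label{est}
\partial(\Theta F)\cap\varphi(W)\subset\varphi(\partial F\cap W).
\end{equation}

Set $\Phi=\Theta P_U$. By (S1), the estimate \eqref{est} holds for $\Phi$ with no assumption on $F$. So $\Phi$ induces linear functors $\cT(W')\to\cT(\varphi(W'))$ for all open $W'\subset W$. Applying \eqref{est} to the cone of $P_UF_0\to F_0$ gives $\Phi F_0\simeq\Theta F_0\simeq F_0$ in $\cT(\varphi(W))$.

(iv) \emph{Invertibility.} Let $\Phi'$ be obtained in the same way from $\varphi^{-1}$. Proposition \ref{unique} applies to $\Phi'\Phi$ and to $\Phi\Phi'$. So $\Phi$ and $\Phi'$ are inverse equivalences on small neighborhoods. Their two estimates together give $\partial(\Phi F)=\varphi(\partial F)$.
\end{proof}

\section{Inertia sheaf: definition and requirements}

\subsection{Definitions}

\begin{definition}
Let $X$ be a topological symplectic family with fibres of positive dimension. A \emph{clean triple} in $X$ consists of closed subsets $\Lambda_0,\Lambda_1,\Lambda_2$ whose pairwise intersections are one and the same set $Y$, and such that $Y$ is covered by adapted charts. A chart with values in $B\times T^*\R^N$ is \emph{adapted} if, in this chart, $\Lambda_i$ is the graph of $d_xf_i$, where $f_0=0$ and $f_1,f_2$ are smooth, and each $f_j-f_i$ is clean at the points of $Y$.
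\end{definition}

The set $Y$ is then a topological manifold. The transition maps between adapted charts are only homeomorphisms.

\begin{exemple}\label{smooth}
Let $E\to B$ be a submersion and $Y\subset E$ a closed submanifold. Let $f_0=0,f_1,f_2$ be smooth functions on $E$ such that, for $i\ne j$, $f_j-f_i$ has fibrewise critical set $Y$ and is clean along $Y$. The graphs of the fibrewise differentials form a clean triple in the vertical cotangent bundle of $E$. We denote by $\nu_{ij}\to Y$ the negative bundle of the Hessian of $f_j-f_i$.
\end{exemple}

The categories $\cT(W)$ make sense for open subsets $W$ of this vertical cotangent bundle. For two objects $F,G$, let $\cH(F,G)$ be the sheaf associated with $W\mapsto\Hom_{\cT(W)}(F,G)$. Its stalks are the morphisms between germs.

\begin{lemma}\label{hom}
In Example \ref{smooth}, $\cH(F_{f_i},F_{f_j})|_Y\simeq\bS^{-\nu_{ij}}$ for $i\ne j$.
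\end{lemma}

\begin{proof}
After convolution with $F_{-f_i}$, we are dealing with $F_0$ and $F_g$, where $g=f_j-f_i$. Over an open set $\Omega\subset E$,
\[\Hom(F_0,F_g)=\Gamma_{\{t\ge0\}}(\Omega\times\R;F_g)\simeq\Gamma_{\{g\ge0\}}(\Omega;\bS).\]
If $|g|<\varepsilon$ on $\Omega$, we may replace $\R$ by $]-\varepsilon,\varepsilon[$ here. By Proposition \ref{micro}, the natural map $(\Gamma_{\{g\ge0\}}\bS)|_Y\to\cH(F_0,F_g)|_Y$ is thus an isomorphism on stalks.

Embed a neighborhood of the zero section of $\nu_{ij}$ in $E$ by an exponential map. On its image, $g<0$ outside $Y$. Restriction to this image gives a map
\[(\Gamma_{\{g\ge0\}}\bS)|_Y\to(\Gamma_Y\bS_{\nu_{ij}})|_Y=\bS^{-\nu_{ij}},\]
which is an isomorphism by the local form of $g$.
\end{proof}

\subsection{The inertia sheaf is a $C^0$ invariant}

\begin{thm}\label{inertia}
To every clean triple one can attach a class $\cI\in\pic^0(Y)$ satisfying the following requirements.
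\begin{enumerate}
\item Locality: $\cI$ is compatible with restriction to open subsets of $X$.
\item Invariance: $\cI$ is preserved by symplectic homeomorphisms of clean triples.
\item Normalization: in Example \ref{smooth}, $\cI=\bS^{\nu_{02}-\nu_{01}-\nu_{12}}$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) \emph{The space of choices.} For $W\subset X$ open, consider tuples
\[(\mathcal C,\ \partial,\ C_0,C_1,C_2,\ u_1,u_2).\]
Here $\mathcal C$ is a presentable $\cT_B$-module, $\partial$ assigns a closed subset of $W$ to each isomorphism class of objects, the $C_i$ are objects, and $u_i\colon C_0\to C_i$ are morphisms. We impose two conditions.
\begin{itemize}
\item For some adapted chart whose domain contains $W$, the data $(\mathcal C,\partial,C_0,C_1,C_2)$ are equivalent to $(\cT(W),\partial,F_0,F_{f_1}[d_1],F_{f_2}[d_2])$ for some integers $d_1,d_2$.
\item Each $u_i$ trivializes the invertible sheaf $\cH(C_0,C_i)|_{Y\cap W}$.
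\end{itemize}
Let $\cD(W)$ be the $\infty$-groupoid of such tuples. For $W'\subset W$, we restrict a tuple by taking the quotient by the objects whose $\partial$ misses $W'$. The universal property of quotients makes $\cD$ a presheaf of spaces. The sheaves $\cH$ are defined from these quotients, so they depend only on the tuple. Hence we have a map of presheaves
\begin{equation}\label{map}
\cD(W)\longrightarrow\{\text{invertible sheaves on }Y\cap W\},
\end{equation}
sending a tuple to $\cH(C_1,C_2)|_{Y\cap W}$. This sheaf is invertible by Lemma \ref{hom}.

We claim that the stalk $\cD_y$ is contractible for every $y\in Y$. It is nonempty by Lemma \ref{hom}.

(ii) \emph{The stalk is connected.} Take two tuples, given by two adapted charts with functions $f_i$ and $f_i'$. After translations, both charts send $y$ to $o$. The transition map preserves the zero section. Let $\Phi$ be its quantization by Theorem \ref{quant}. For $i=1,2$, put $F=F_{-f_i'}*\Phi F_{f_i}$. Then $\partial F\subset B\times L$ near $o$. Naturally in $V\in\cG_0$, we have
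\begin{align*}
\Hom_\cG(F,V*F_{-f_i'})&\simeq\Hom_\cG(\Phi F_{f_i},V*F_0)\\
&\simeq\Hom_\cG(F_{f_i},V*F_0)\simeq\Hom_\cG(F_0,V*F_{-f_i}).
\end{align*}
The middle step uses that $\Phi$ is a linear equivalence fixing $F_0$. Thus $\gamma_{-f_i'}(F)\simeq\gamma_{-f_i}(F_0)$. By Lemma \ref{morse}, both this pro-object and $\gamma_{-f_i'}(F_0)$ are shifts of $A$. Proposition \ref{recog} shows that $F$ is a shift of $F_0$ in $\cG$.

It follows that $\Phi C_i$ is a shift of $C_i'$. Both $\Hom_\cG(F_0,\Phi C_i)$ and $\Hom_\cG(F_0,C_i')$ are $\bS$, with generators $\Phi u_i$ and $u_i'$. So the shift is zero and $\Phi u_i=\pm u_i'$. After changing the sign of the isomorphism $\Phi C_i\simeq C'_i$ if necessary, $\Phi$ identifies the two tuples near $y$.

(iii) \emph{Its loop space is contractible.} An automorphism of the germ of a tuple consists of a germ of linear autoequivalence $\Psi$ preserving $\partial$, an isomorphism $\Psi C_0\simeq C_0$, and isomorphisms $\Psi C_i\simeq C_i$ under $C_0$ for $i=1,2$. By the two assertions of Proposition \ref{unique}, the first two pieces of data form a contractible space. So we may take both to be identities. The remaining data are the fibres over $u_i$ of the maps
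\[-\circ u_i\colon\End_\cG(C_i)\to\Hom_\cG(C_0,C_i).\]
These maps send a generator of $\bS$ to a generator of $\bS$, so their fibres are contractible. The claim is proved.

(iv) \emph{Gluing.} Let $\cD_Y$ be the restriction to $Y$ of the sheafification of $\cD$. On a topological manifold, equivalences of sheaves of spaces are detected on stalks \cite[7.2.1.12, 7.2.3.6]{Lu}. So $\cD_Y$ is the terminal sheaf, and it has a unique global section. Invertible sheaves satisfy descent, so \eqref{map} extends to $\cD_Y$. We define $\cI$ to be the image of this section. The construction is local and uses only the maximal atlas and the sets $\Lambda_i$. This proves (1) and (2).

(v) \emph{Normalization.} In Example \ref{smooth}, extend $\nu_{01}$ and $\nu_{02}$ to a tubular neighborhood of $Y$ in $E$. Put $C_0=F_0$ and $C_i=F_{f_i}\otimes\bS^{\nu_{0i}}$. By the proof of Lemma \ref{hom}, the sheaf on $E$ of morphisms $C_0\to C_i$ restricts to $\bS_Y$ on $Y$. Its unit section extends to a morphism $u_i$ over a neighborhood of $Y$. These data give compatible elements of $\cD(W)$ for all small $W$, hence the section of $\cD_Y$. By Lemma \ref{hom},
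\[\cI=\cH(C_1,C_2)|_Y=\bS^{\nu_{02}-\nu_{01}-\nu_{12}}.\qedhere\]
\end{proof}

\begin{rem}
The virtual dimension of $\cI$ is, up to normalization, the inertia index of three Lagrangians \cite[Appendix]{KS}. With coefficients in a field, only this integer and an orientation would remain. This is why we work over $\bS$.
\end{rem}

\section{Formulae}

\subsection{Cyclic permutations}

Let $q=3^r$ with $r\ge1$, and put $R_q=(\Z/q)[x]/(x^q-1)$. Since $q$ is a prime power, $x-1$ is nilpotent in $R_q$. Fix $m\ge1$ such that $(x-1)^{m+1}=0$. Let the generator of $\Z/q$ act on $S^{2m+1}\subset\C^{m+1}$ by $e^{2\pi i/q}$, and let $B_q$ be the quotient lens space. Let $\chi$ be the line bundle on $B_q$ attached to the standard character or to its inverse. The choice depends only on sign conventions and is made in the proof below. Put
\[\rho_q=\chi\oplus\chi^2\oplus\dots\oplus\chi^{(q-1)/2}.\]

Let $M$ be a topological symplectic family over $B$, and let $\overline M$ be the same family with the opposite symplectic structure. The generator of $\Z/q$ acts on $M^q$ and on $\overline M{}^q$ by the cyclic permutation $\sigma$. Then
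\[X=(M^q\times\overline M{}^q\times S^{2m+1})/(\Z/q)\]
is a topological symplectic family over $B\times B_q$. The graphs of $\id$, $\sigma$ and $\sigma^{-1}$ are invariant under $\Z/q$. They define closed subsets $\Lambda_0,\Lambda_1,\Lambda_2$ of $X$. Since $q$ is odd, any two of them meet along the small diagonal $Y=M\times B_q$.

Near a point of $Y$, use the same chart of $M$ on all $2q$ factors. The $\Lambda_i$ become linear Lagrangian subspaces. After a linear symplectic change of coordinates, they are the graphs of the differentials of three quadratic forms, the first one being zero. So the triple is clean. We denote its inertia sheaf by
\[\cI_q(M)\in\pic^0(M\times B_q).\]
By Theorem \ref{inertia}, this class is compatible with restriction to open subsets of $M$ and is preserved by symplectic homeomorphisms.

\begin{prop}\label{formula}
If $M$ is a smooth family, then $\cI_q(M)=\bS^{-TM\otimes\rho_q}$.
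\end{prop}

\begin{proof}
Along $\Lambda_0$, the vectors $(v,-v)$ form a Lagrangian complement to $\Lambda_0$. By Weinstein's theorem with parameters, we can identify a neighborhood of $\Lambda_0$ with a neighborhood of the zero section in its vertical cotangent bundle, so that the cotangent fibres are tangent to this complement. Since $-1$ is not an eigenvalue of $\sigma$, near $Y$ the sets $\Lambda_1$ and $\Lambda_2$ are graphs of fibrewise closed forms vanishing on $Y$. These forms have primitives $f_1,f_2$ vanishing on $Y$.

We compute the Hessians. On tangent vectors along $Y$, the identification is
\[(z,w)\mapsto\Bigl(\frac{z+w}2,\ \pm i(w-z)\Bigr),\]
where covectors are identified with vectors by a compatible metric, and the sign is universal. If $w=e^{i\theta}z$ with $|\theta|<\pi$, then
\[i(w-z)=-2\tan(\theta/2)\,\frac{z+w}2 .\]
So the Hessian $Q$ of $f_1$ is $\mp2\tan(\theta/2)$ times the metric on the $e^{i\theta}$-eigenspace of $\sigma$. The Hessian of $f_2$ is $-Q$, and that of $f_2-f_1$ is $-2Q$. The kernel of $Q$ is the vertical tangent space of $Y$. By the Morse--Bott lemma with parameters, we are in the situation of Example \ref{smooth} near $Y$, and $\nu_{02}=\nu_{12}$.

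The eigenbundles of $\sigma$ on $Y$ are the $TM\otimes\chi^j$. The bundle $\nu_{01}$ is the sum of those for which $\theta$ has one fixed sign. For the appropriate choice of $\chi$, this sum is $TM\otimes\rho_q$. We conclude by Theorem \ref{inertia}.
\end{proof}

\subsection{Chern classes}

Fix an odd integer $k\ge1$. Let $\beta\in\widetilde K^0(S^{2k})$ be the generator with $\langle\ch_k\beta,[S^{2k}]\rangle=1$. In the appendix we construct a homomorphism $e_q$ from the group of invertible sheaves of virtual dimension $0$ on $S^{2k}\times B_q$ to $\Z/q$, and we show that $e_q(\bS^{\beta\otimes\rho_q})$ is a unit.

Let $\alpha\in\pi^s_{2k}(M_+)$ be a stable homotopy class. Since $\pic$ is a cohomology theory, we can pull $\cI_q(M)$ back to $S^{2k}\wedge(B_q)_+$ by $\alpha\wedge\id$, and then to $S^{2k}\times B_q$. We denote the result by $\alpha^*\cI_q(M)$ and put
\[\kappa_q(\alpha)=-\,\frac{e_q(\alpha^*\cI_q(M))}{e_q(\bS^{\beta\otimes\rho_q})}\in\Z/q .\]
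This is additive in $\alpha$ and invariant under symplectic homeomorphisms.

Suppose that $M$ is smooth. Then $\alpha^*TM=d\beta$ in $K$-theory, where $d$ is the integer $\langle\ch_k(TM),\alpha\rangle$. As $J$ is a map of spectra, Proposition \ref{formula} gives $\alpha^*\cI_q(M)=\bS^{-d\beta\otimes\rho_q}$. Therefore
\begin{equation}\label{kappa}
\kappa_q(\alpha)\equiv\langle\ch_k(TM),\alpha\rangle\pmod q .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that $h^*\ch_k(TM')=\ch_k(TM)$ for all $k\ge1$.

Let $k$ be odd and $\alpha\in\pi^s_{2k}(M_+)$. By \eqref{kappa}, the integers $\langle\ch_k(TM),\alpha\rangle$ and $\langle\ch_k(TM'),h_*\alpha\rangle$ are congruent modulo every power of $3$. So they are equal. Since $\pi^s_{2k}(M_+)\otimes\Q=H_{2k}(M;\Q)$, the two classes agree.

For $k$ even, $2\,\ch_k(TM)=\ch_k(TM\otimes_\R\C)$ is a universal polynomial in the rational Pontryagin classes of $TM$. These classes depend only on the underlying topological microbundle \cite{No,KiS}, and $h$ identifies the vertical tangent microbundles of $M$ and $M'$.
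\end{proof}

\begin{thm}\label{extension}
One can attach classes $c_k(M)\in H^{2k}(M;\Q)$ to every topological symplectic family $M$, so that they are compatible with restriction to open subsets, are preserved by symplectic homeomorphisms, and are the Chern classes of $TM$ when $M$ is smooth.
\end{thm}

\begin{proof}
It suffices to define the components of the Chern character. For $k$ even, use the rational Pontryagin classes of the vertical tangent microbundle. For $k$ odd, fix a nonprincipal ultrafilter on the exponents $r$. The limit of the $\kappa_{3^r}$ along it is a homomorphism from $\pi^s_{2k}(M_+)$ to the $3$-adic integers, hence a class in $H^{2k}(M;\Q_3)$. By \eqref{kappa}, this class is $\ch_k(TM)$ when $M$ is smooth. Finally, apply a fixed $\Q$-linear retraction $\Q_3\to\Q$.
\end{proof}

\section{Discussions}

\subsection{Chern numbers}

\begin{coroll}\label{numbers}
Let $h\colon M\to M'$ be a symplectic homeomorphism between closed symplectic manifolds. Then $M$ and $M'$ have the same Chern numbers, and hence the same complex cobordism class. If $H^*(M;\Z)$ has no torsion, then $h^*TM'\simeq TM$ as complex vector bundles.
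\end{coroll}

\begin{proof}
The map $h$ preserves orientations, being locally a limit of embeddings which do. So the first assertion follows from Theorem \ref{main}. If the cohomology has no torsion, the Chern character is injective on $K^0(M)$, so the two bundles are stably isomorphic. On a complex of dimension $2n$, stably isomorphic complex bundles of rank $n$ are isomorphic.
\end{proof}

For comparison, Kotschick \cite{Ko} proved that a linear combination of Chern numbers of projective varieties is an oriented homeomorphism invariant only if it is a combination of the Euler and Pontryagin numbers.

\begin{exemple}
For each integer $d\ge0$, there is a complex bundle of rank $4$ on $S^6$ with $c_3=2d$. Its underlying real bundle is trivial, since $\pi_5(SO(8))=0$. By Gromov's $h$-principle \cite{Gr}, it is the tangent bundle of an exact symplectic form $\omega_d$ on $S^6\times\R^2$. These forms live on the same smooth manifold, and all have $[\omega_d]=0$ and $c_1=0$. By Theorem \ref{main}, no two of them are symplectically homeomorphic.
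\end{exemple}

\subsection{Groups of symplectic homeomorphisms}

With its $C^\infty$ topology, $\Symp(\R^{2n})$ retracts onto $U(n)$. Let $\overline{\Symp}(\R^{2n})$ be its closure in the group of homeomorphisms, with the compact-open topology.

\begin{coroll}\label{group}
The inclusion $U(n)\to\overline{\Symp}(\R^{2n})$ is injective on rational homotopy groups.
\end{coroll}

\begin{proof}
The rational homotopy of $U(n)$ lies in degrees $2k-1$ with $1\le k\le n$. It is detected by the class $c_k$ of the bundle over $S^{2k}$ obtained by clutching. Suppose that the clutching map is null-homotopic in $\overline{\Symp}(\R^{2n})$. Then this bundle, as a family over $B=S^{2k}$, is symplectically homeomorphic to the trivial family. Its vertical tangent bundle is the pull-back of the bundle itself. By Theorem \ref{main}, $c_k=0$.
\end{proof}

For odd $k<n$, these classes already vanish rationally in $SO(2n)$. Their survival is therefore a symplectic phenomenon.

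\subsection{Torsion}

Our argument gives no result on integral Chern classes. Integral Pontryagin classes are not topological invariants, so the following question could have either answer.

\begin{question}
Does every symplectic homeomorphism preserve the integral Chern classes?
\end{question}

We also do not know whether the classes of Theorem \ref{extension} depend on the two choices made in its proof when $M$ is not smooth.

\appendix

\section{An $e$-invariant over lens spaces}

The construction below is a variant of Adams' $e$-invariant \cite{Ad}. We keep the notations $q$, $R_q$, $B_q$, $\rho_q$ and $\beta$, and $k$ is odd.

\begin{prop}
There is a homomorphism $e_q$ from the group of invertible sheaves of virtual dimension $0$ on $S^{2k}\times B_q$ to $\Z/q$ such that $e_q(\bS^{\beta\otimes\rho_q})$ is a unit.
\end{prop}

\begin{proof}
(i) \emph{A linear form.} By \cite[\S2.7]{At} and Bott periodicity,
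\[K^0(S^{2k}\times B_q)=\Z[x,\beta]/(x^q-1,\ (x-1)^{m+1},\ \beta^2),\qquad x=[\chi].\]
By our choice of $m$, this ring, with $2$ inverted, maps to $R_q[\beta]/(\beta^2)$. The Adams operation $\psi^2$ acts by $x\mapsto x^2$ and $\beta\mapsto2^k\beta$.

Define a linear form $I\colon R_q\to\Z/q$ by $I(x^a)=a^{-k}$ if $3\nmid a$, and $I(x^a)=0$ otherwise. For $w\in R_q$ we have
\begin{equation}\label{I}
I(w(x^j))=I(x^j)\,I(w).
\end{equation}

(ii) \emph{Definition of $e_q$.} A stable spherical fibration on $S^{2k}\times B_q$ is orientable, because $q$ is odd. The odd integral cohomology of this space has no torsion, while the differentials of the Atiyah--Hirzebruch spectral sequence have torsion values. So the differentials from even to odd degree vanish for the Thom spectrum, and the fibration has a Thom class $U$ in $K$-theory.

In virtual dimension $0$, after inverting $2$, we can write
\[\psi^2U=u_0(1+w\beta)\,U,\]
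where $u_0,w\in K^0(B_q)[1/2]$ and $u_0$ is a unit. We set $e_q=I(w)$. Multiplying $U$ by a unit $v_0(1+v\beta)$ adds $2^kv(x^2)-v(x)$ to $w$. By \eqref{I}, this does not change $I(w)$. So $e_q$ is well defined. It is additive because Thom classes multiply.

(iii) \emph{Computation.} For a complex bundle $\xi$, the usual Thom class satisfies $\psi^2U=\lambda_1(\xi)U$, where $\lambda_t(\xi)=\sum_it^i\Lambda^i\xi$. This extends multiplicatively to virtual bundles once $2$ is inverted. Moreover $\lambda_1(\xi\otimes\chi^j)=\lambda_{x^j}(\xi)$. Since products vanish in $\widetilde K^0(S^{2k})$ and $\psi^i\beta=i^k\beta$, Newton's formula gives
\[\lambda_t(\beta)=1+\phi(t)\beta,\qquad\phi(t)=\sum_{i\ge1}(-1)^{i-1}i^{k-1}t^i=\vartheta^{k-1}\Bigl(\frac t{1+t}\Bigr),\qquad\vartheta=t\frac d{dt}.\]
This is an identity with coefficients in $\Z[t,(1+t)^{-1}]$. As $1+x^j$ is invertible once $2$ is, we may substitute $t=x^j$. Using \eqref{I}, we get
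\[e_q(\bS^{\beta\otimes\rho_q})=\sum_{j=1}^{(q-1)/2}I(\phi(x^j))=I(\phi(x))\sum_{j=1}^{(q-1)/2}I(x^j).\]

We reduce modulo $3$. Since $k$ is odd, $I(x^a)\equiv a$ for every $a$. So the last sum is congruent to $(q^2-1)/8\equiv1$. For the same reason, $I(w)\equiv(\vartheta w)(1)$, computed in $(\Z/3)[x]/(x^3-1)$. On this ring $\vartheta=x\,d/dx$ is a derivation, and $\vartheta^3=\vartheta$. Hence
\[I(\phi(x))\equiv\vartheta^k\Bigl(\frac x{1+x}\Bigr)\Big|_{x=1}\equiv\vartheta\Bigl(\frac x{1+x}\Bigr)\Big|_{x=1}=\frac14\equiv1\pmod3 .\]
Both factors are units in $\Z/q$.
\end{proof}

\end{document}
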